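# Compactness of critical four-manifolds without a non-collapsing hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tian and Viaclovsky proved orbifold compactness for critical metrics in dimension four, assuming bounds on the $L^2$ curvature, the Sobolev constant, the volume and the first Betti number. We keep only the $L^2$ bound. We prove the universal estimate $\operatorname{Vol}B(p,r)\le Cr^4(1+\int|Rm|^2)$ and a corresponding estimate for the high-curvature set. We show that the thick parts of any sequence with bounded $L^2$ curvature subconverge to an orbifold. We also give a necessary and sufficient condition for the manifolds themselves to subconverge to a multi-fold.

## 1. Introduction

Call a metric on a four-manifold *critical* if it has constant scalar curvature and is Bach-flat (for instance half-conformally flat), or is Kähler, or has harmonic curvature. Throughout, $M$ and $M_i$ are complete connected critical four-manifolds. The letters $c,C$ denote positive absolute constants, and $\omega_4$ is the volume of the Euclidean unit ball.

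Our orbifolds have isolated singularities, and their metrics are smooth in uniformizing charts. A *multi-fold* is a connected space obtained from finitely many complete orbifolds, each with finitely many singular points, by identifying finitely many points. Convergence to a multi-fold means pointed Gromov–Hausdorff convergence that is smooth away from a finite set, together with convergence of the volume measures.

### Previous results

Suppose that
$$\int_{M_i}|Rm|^2\le\Lambda. \tag{1.1}$$
Tian and Viaclovsky [TV2, Theorems 1.1 and 1.2], building on [TV1], proved subconvergence to a multi-fold and an upper bound on volume ratios. They assumed in addition a Sobolev constant bound, a lower volume bound and a bound on $b_1$.

In [TV3] they showed that one may either drop the bound on $b_1$, or weaken the Sobolev bound to
$$\operatorname{Vol}B(x,r)\ge v r^4\quad\text{for all } i,\text{ all }x\in M_i\text{ and all }r\le r_0. \tag{1.2}$$
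Anderson's compactness theorem [An, Theorem 1.1] assumes (1.2) and a small-curvature estimate, but no bound on $b_1$. The $\varepsilon$-regularity theorem under (1.2) is proved in [TV3] and [Ca]. Chen and Weber [CW] treat extremal Kähler metrics with a Sobolev bound. Recently Zhang and Zhou [ZZ] showed that non-collapsing at all scales implies a Sobolev bound for polarized constant scalar curvature Kähler surfaces with bounded volume and scalar curvature.

All these results require non-collapsing at every point and every small scale. Removing the Sobolev assumption and understanding collapse is Problem 3 in the last section of [TV2]. Collapse was treated for Einstein metrics by Cheeger and Tian [CT], and for critical metrics with a lower Ricci bound by Weber [W2]. The approach of [CT], pursued for extremal Kähler surfaces in [W1], rests on an $\varepsilon$-regularity theorem with no volume factor. Ge and Jiang [GJ] showed that such a theorem is false for scalar-flat Kähler surfaces.

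### New results

The *curvature radius* is
$$\rho(x)=\sup\{r:|Rm|\le r^{-2}\text{ on }B(x,r)\}=\inf_y\max\{d(x,y),|Rm(y)|^{-1/2}\}.$$
It is finite and 1-Lipschitz unless $M$ is flat. We write $B(A,r)$ for the $r$-neighbourhood of a set $A$.

**Theorem A.** *There is an absolute constant $C_0$ such that for every $M$, every Borel set $A\subset M$ and every $s>0$,*
$$\operatorname{Vol}\{x\in A:\rho(x)\le s\}\le C_0\,s^4\int_{B(A,4s)}|Rm|^2. \tag{1.3}$$
*Consequently, for all $p\in M$ and $r>0$,*
$$\operatorname{Vol}B(p,r)\le Cr^4\Big(1+\int_{B(p,9r)}|Rm|^2\Big), \tag{1.4}$$
$$\int_{B(p,9r)}|Rm|^2<\frac{\operatorname{Vol}B(p,r)}{16\,C_0\,r^4}\quad\Longrightarrow\quad\rho(p)>r. \tag{1.5}$$

Estimate (1.4) removes the Sobolev, Betti number and lower volume hypotheses from the known volume bounds. Its linear dependence on $\int|Rm|^2$ is optimal (Example 1). Statement (1.5) is an $\varepsilon$-regularity theorem that involves the volume of only one ball.

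Given base points $p_i\in M_i$, define the *thick parts*
$$K_i(m)=\{x\in B(p_i,m):\rho_i(x)\ge 1/m,\ \operatorname{inj}(x)\ge1/m\}.$$
We say that *the thick parts converge to* a Riemannian manifold $(X,g)$, possibly empty or disconnected, if there are open sets $U_i$ exhausting $X$ and embeddings $\phi_i:U_i\to M_i$ with the following properties:

- $\phi_i^*g_i\to g$ smoothly on compact sets.
- For each compact $K\subset X$ there is an $m$ with $\phi_i(K)\subset K_i(m)$ for large $i$.
- For each $m$ there is a compact $K\subset X$ with $K_i(m)\subset\phi_i(K)$ for large $i$.

A point $x$ with $\rho(x)<\infty$ is *$\kappa$-noncollapsed* if $\operatorname{Vol}B(x,\rho(x)/2)\ge\kappa\rho(x)^4$.

**Theorem B.** *Assume only (1.1). After passing to a subsequence, the thick parts converge to $X=O\setminus S$, where $O$ is a critical orbifold and $S$ is a closed discrete set containing its singular points. The functions $\rho_i\circ\phi_i$ converge to a function $\rho:X\to(0,\infty]$, and the following hold.*

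1. *Near each $q\in S$ we have $\rho=d(\cdot,q)$. The local groups satisfy $\sum_{q\in S}|\Gamma_q|^{-1}\le C\Lambda$.*
2. *The points of $S$ account for the whole high-curvature volume to leading order:*
$$\lim_{s\to0}s^{-4}\operatorname{Vol}\{\rho\le s\}=\omega_4\sum_{q\in S}|\Gamma_q|^{-1}.$$
3. *Let $x_k\in X$ be $\kappa$-noncollapsed for a fixed $\kappa>0$. If $\rho(x_k)\to0$, a subsequence converges to a point of $S$. If $\rho(x_k)\to\infty$, a subsequence tends to infinity in an asymptotically locally Euclidean (ALE) end.*

We do not prove that $O$ is always complete. Statements (2) and (3) say that any further degeneration at finite distance is collapsed and has zero volume density.

For closed anti-self-dual or Kähler four-manifolds, the Gauss–Bonnet and signature formulas bound $\int|Rm|^2$ in terms of the topology and $\int R^2$. Thus Theorem B applies, for example, to every sequence of scalar-flat anti-self-dual metrics on a fixed closed manifold.

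Our third theorem determines when the convergence in [TV2, Theorem 1.1] holds. Put
$$v=\inf_{R>0}\ \limsup_{r\to0}\ \liminf_{i\to\infty}\ \inf_{x\in B(p_i,R)}\frac{\operatorname{Vol}B(x,r)}{r^4}.$$

**Theorem C.** *Assume (1.1). If $v>0$, then a subsequence converges to a critical multi-fold $Y$, smoothly away from at most $C\Lambda/v$ points. Conversely, every sequence that converges to a multi-fold has $v>0$. Moreover:*

1. *If the $M_i$ are Kähler, then $Y$ is a Kähler orbifold.*
2. *If $\limsup_{r\to\infty}r^{-4}\inf_{y\in Y}\operatorname{Vol}B(y,r)>0$, then $Y$ is the union of a compact set and finitely many ALE ends.*

In the definition of $v$, the limit $i\to\infty$ is taken before $r\to0$. So $v>0$ permits arbitrary collapse at scales tending to zero. Example 2 shows that this condition is strictly weaker than (1.2), and that a volume bound at one fixed scale does not suffice. Conclusions (2) and (4) of [TV2, Theorem 1.1] depend on the exact form of the Sobolev inequality, as noted there, and we do not assert them.

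**Corollary D.** *If $\int_M|Rm|^2<\infty$, then*
$$\lim_{r\to\infty}\frac{\operatorname{Vol}B(p,r)}{\omega_4r^4}=\sum_{\text{ALE ends }E}|\Gamma_E|^{-1}.$$
*In particular, quartic volume growth about a single point forces an ALE end.*

The main new tool is the vector field (3.4), whose divergence is at most $C|Ric|^2$, even across the cut locus. It combines the Riccati equation with the Einstein tensor so that the terms linear in curvature cancel. The use of the Einstein tensor is in the spirit of the Pohozaev–Schoen identity, and weighted Riccati estimates appear in [PW]. For the use of the curvature radius in the Einstein case, see [CT] and [CN].

## 2. Results that we quote

Critical metrics satisfy $\Delta Ric=Rm*Ric$ with universal coefficients [TV2, §2]. We use this only through the following two facts.

**(F1)** [Ca, §2]. If $|Rm|\le r^{-2}$ on $B(x,r)$, then $|\nabla^kRm|\le C_kr^{-2-k}$ on $B(x,r/2)$. No volume hypothesis is needed, because the estimate is made after pulling back by $\exp_x$.

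**(F2)** [AV, Theorem 1.9]. Let $g$ be critical on a punctured neighbourhood of the vertex of a flat cone $(\mathbb R^4/\Gamma,g_0)$. Suppose that
$$\partial^k(g-g_0)=o(|z|^{-k})\quad\text{for all }k\ge0 \tag{2.1}$$
as $z\to0$. Then, after a diffeomorphism, $g$ extends to a smooth orbifold metric.

An end is *ALE* if (2.1) holds as $z\to\infty$. The argument of [AV, Theorem 1.4] improves this to decay of order 2, but we do not need that.

We also use standard comparison geometry, the local Cheeger–Gromov compactness theorem, and the following estimate from [CGT]: if $|Rm|\le r^{-2}$ on $B(x,r)$, then lower bounds for $r^{-4}\operatorname{Vol}B(x,r)$ and for $\operatorname{inj}(x)/r$ are equivalent.

## 3. Proof of Theorem A

We may assume that $M$ is not flat.

### 3.1. An adapted distance function

Set
$$\ell(y)=\tfrac1{100}|Rm(y)|^{-1/2}\in(0,\infty],\qquad u_0(x)=\min_y\big(\ell(y)+\tfrac12d(x,y)\big).$$
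Then $u_0$ is $\frac12$-Lipschitz, $u_0\le\ell$, and $\rho/100\le u_0<\rho$. Call $y$ a *contact point* if $u_0(y)=\ell(y)$. By the Lipschitz bound, every minimizer in the definition of $u_0(x)$ is a contact point.

Choose a maximal family of contact points $y_j$ such that the balls $B_j=B(y_j,\ell_j/20)$ are disjoint, where $\ell_j=\ell(y_j)$. This family is locally finite, because $u_0$ is bounded below on bounded sets. Put $d_j=d(\cdot,y_j)$ and
$$u=\min_j(\ell_j+d_j).$$

Clearly $u$ is 1-Lipschitz, $u\ge u_0$, and $u(y_j)=\ell_j$. We claim that $u\le2u_0$. Let $y$ be a minimizer for $u_0(x)$. By maximality there is a $j$ with $d(y,y_j)<(\ell(y)+\ell_j)/20$. Since $\ell_j\le\ell(y)+\frac12d(y,y_j)$, this gives $d(y,y_j)<\ell(y)/9$. Hence
$$u(x)\le\ell(y)+\tfrac32d(y,y_j)+d(x,y)\le2u_0(x).$$

Let $G=Ric-\frac12Rg$. In dimension four, $|G|=|Ric|\le2|Rm|$. Therefore
$$\rho/100\le u<2\rho,\qquad u^2|Rm|\le4\cdot10^{-4},\qquad u^2|G|=u^2|Ric|\le10^{-3}. \tag{3.1}$$
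By the Lipschitz bound and (F1),
$$|Rm|\le u(x)^{-2}\text{ on }B(x,\tfrac12u(x)),\qquad|\nabla^kRm|\le C_ku(x)^{-2-k}\text{ on }B(x,\tfrac14u(x)). \tag{3.2}$$
Since $|Rm(y_j)|=10^{-4}\ell_j^{-2}$, the gradient bound gives $|Rm|\ge c\ell_j^{-2}$ on $B(y_j,c\ell_j)$. The Bishop–Gromov inequality then yields
$$\ell_j^{-4}\operatorname{Vol}B_j\le C\int_{B_j}|Rm|^2. \tag{3.3}$$

Let $\Omega_j$ be the set of points $x\ne y_j$, outside the cut locus of $y_j$, at which $j$ is the only minimizing index in the definition of $u$. It is open, and by the triangle inequality it is star-shaped about $y_j$.

The set $\Omega=\bigcup\Omega_j$ has full measure. To see this, suppose that $\ell_j+d_j=\ell_k+d_k$, with $j\ne k$, at a point where both functions are smooth. If their gradients agreed there, then $y_j$ and $y_k$ would lie on one minimizing geodesic from that point. This would give $d(y_j,y_k)=|\ell_j-\ell_k|\le\frac12d(y_j,y_k)$, which is impossible. So such points form a hypersurface.

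### 3.2. The vector field

On $\Omega$ the function $u$ is smooth and $|\nabla u|=1$. Define
$$N=\nabla^2(u^2/2)-g=u\nabla^2u+du\otimes du-g,\qquad h=\operatorname{tr}N=u\Delta u-3.$$
Note that $N(\nabla u,\cdot)=0$. Set
$$Z=Z_1+Z_2,\qquad Z_1=u^{-3}\nabla u-u^{-1}G(\nabla u),\qquad Z_2=u^{-3}e^{2h}\nabla u. \tag{3.4}$$
Let $M'=M\setminus\bigcup_jB(y_j,\ell_j/40)$.

**Lemma 3.1.** *On $\Omega\cap M'$ we have $|Z|\le Cu^{-3}$, $|\operatorname{div}Z_2|\le Cu^{-4}$, and*
$$\operatorname{div}Z\le-c\,u^{-4}\min(|N|,|N|^2)+C|Ric|^2.$$

*Proof.* If $x\in\Omega_j\cap M'$, then $d_j(x)\ge u(x)/41$. Apply Hessian comparison on the last segment of length $u(x)/41$ of the geodesic from $y_j$ to $x$. By (3.2), this gives $u\nabla^2u\le\coth(1/41)\,g\le42g$. So the three eigenvalues of $N$ on $\nabla u^\perp$ lie in $[h-82,41]$, and $h\le123$. In particular $|Z|\le Cu^{-3}$.

Write $Q=u^2Ric(\nabla u,\nabla u)$. The Riccati equation is
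$$\langle\nabla u,\nabla\Delta u\rangle=-|\nabla^2u|^2-Ric(\nabla u,\nabla u).$$
Since $u^2|\nabla^2u|^2=|N|^2+2h+3$, it becomes
$$u\langle\nabla u,\nabla h\rangle=-h-|N|^2-Q.$$
Also $\operatorname{div}(u^{-3}\nabla u)=u^{-4}h$. Hence
$$u^4\operatorname{div}Z_2=-e^{2h}\big(h+2|N|^2+2Q\big).$$
This is bounded, because $h\le123$ and $|N|\le C(1+|h|)$.

Next, $\operatorname{div}G=0$ and $\operatorname{tr}G=-R$. Thus
$$u^2\operatorname{div}\big(u^{-1}G(\nabla u)\big)=\langle G,N\rangle+\operatorname{tr}G-2G(\nabla u,\nabla u)=\langle G,N\rangle-2Ric(\nabla u,\nabla u).$$
Combining these identities gives
$$u^4\operatorname{div}Z=h(1-e^{2h})-2e^{2h}|N|^2+2(1-e^{2h})Q-u^2\langle G,N\rangle. \tag{3.5}$$
The first two terms are nonpositive. We distinguish two cases.

If $-1\le h\le123$, then $|1-e^{2h}|\le C|N|$. So (3.5) is at most
$$-2e^{-2}|N|^2+C|N|\,u^2|Ric|\le-e^{-2}|N|^2+Cu^4|Ric|^2.$$

If $h<-1$, then $|N|\le144|h|$. The first term of (3.5) is at most $-0.8|h|$. By (3.1), the last two terms sum to at most $10^{-3}(2+144|h|)\le0.2|h|$. So (3.5) is at most $-c|N|$. ∎

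The function $u$ is locally semiconcave away from the points $y_j$. There $\nabla u$ has locally bounded variation, and the distributional Hessian of $u$ is
$$\nabla^2u\,dV-\sigma.$$
Here $\nabla^2u$ is the classical Hessian on $\Omega$, and $\sigma$ is a singular measure with values in nonnegative symmetric tensors. Define a measure on $M'$ by
$$\mathcal D=u^{-4}\min(|N|,|N|^2)\,dV+u^{-3}\operatorname{tr}\sigma.$$

**Lemma 3.2.** *For every Lipschitz function $\varphi\ge0$ on $M$ with compact support in $M'$,*
$$-\int\langle\nabla\varphi,Z\rangle+c\int\varphi\,d\mathcal D\le C\int\varphi\,|Ric|^2.$$

*Proof.* The product rule for a Lipschitz tensor and a vector field of bounded variation gives
$$-\int\langle\nabla\varphi,Z_1\rangle=\int_\Omega\varphi\operatorname{div}Z_1-\int\varphi\,u^{-3}\langle g-u^2G,d\sigma\rangle.$$
By (3.1), $g-u^2G\ge\frac12g$.

For $Z_2$, use polar coordinates $\Omega_j=\{(t,\theta):0<t<t_j(\theta)\}$, with $dV=J\,dt\,d\theta$. There $Z_2=f\partial_t$ with $f\ge0$, and $J\operatorname{div}Z_2=\partial_t(fJ)$. Since $\varphi$ vanishes near $t=0$,
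$$\int_0^T\partial_t(\varphi fJ)\,dt=(\varphi fJ)(T,\theta)\ge0\qquad\text{for }T<t_j(\theta).$$
Let $T\uparrow t_j(\theta)$, integrate in $\theta$, and sum over $j$. This is legitimate because $Z_2$ and $\operatorname{div}Z_2$ are bounded on the support of $\varphi$. We obtain
$$-\int\langle\nabla\varphi,Z_2\rangle\le\int_\Omega\varphi\operatorname{div}Z_2.$$
Add the relations for $Z_1$ and $Z_2$ and apply Lemma 3.1. ∎

### 3.3. Conclusion of the proof

By monotone convergence we may assume that $A$ is bounded. Let $d_A=d(\cdot,A)$. For $t>0$ put
$$\chi=\Big(1-\frac{u+d_A/2}{t}\Big)_+,\qquad W=\{\chi>0\}\subset B(A,2t).$$
Let $\eta=(40d_j/\ell_j-1)_+$ on each $B_j$, and $\eta=1$ elsewhere. We apply Lemma 3.2 to $\varphi=\eta\chi$.

On $W$ we have $u<t$. So by (3.1), almost everywhere on $W$,
$$-\langle\nabla\chi,Z\rangle=\frac1t\Big\langle\nabla u+\tfrac12\nabla d_A,Z\Big\rangle\ge\frac{1}{tu^3}\Big(\frac{1+e^{2h}}2-\frac32\cdot10^{-3}\Big)\ge\frac1{4t^4}.$$

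Suppose that $B_j$ meets $W$ at a point $x$. Then $\ell_j\le2u(x)\le2t$ and $\operatorname{diam}B_j\le u(x)$, so $B_j\subset B(A,2t)$. By (3.3),
$$\int_{B_j}|\nabla\eta||Z|+t^{-4}\operatorname{Vol}B_j\le C\int_{B_j}|Rm|^2.$$
The balls $B_j$ are disjoint, so Lemma 3.2 gives
$$t^{-4}\operatorname{Vol}W+\int\eta\chi\,d\mathcal D\le C\int_{B(A,2t)}|Rm|^2. \tag{3.6}$$

Take $t=2s$. Since $u<2\rho$, the set $\{x\in A:\rho(x)\le s\}$ lies in $W$. This proves (1.3).

If $\rho(p)\le r$, then $\rho\le2r$ on $B(p,r)$, and (1.3) gives
$$\operatorname{Vol}B(p,r)\le16C_0r^4\int_{B(p,9r)}|Rm|^2.$$
If $\rho(p)>r$, Bishop's inequality gives $\operatorname{Vol}B(p,r)\le Cr^4$. This proves (1.4) and (1.5). ∎

Taking $A$ to be a point and letting $t\to\infty$ in (3.6), we also obtain
$$\mathcal D\Big(M\setminus\bigcup B_j\Big)\le C\int_M|Rm|^2. \tag{3.7}$$

## 4. A smooth version of the curvature radius

For a smooth function $b>0$, define its *defect* by
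$$\delta=|\nabla^2(b^2/2)-g|+\big||\nabla b|-1\big|+b^2|Rm|.$$
It vanishes for the radial function of a flat cone.

**Proposition 4.1.** *Let $M$ be non-flat, with $\int_M|Rm|^2\le\Lambda$. There is a smooth function $b$ such that*
$$c\rho\le b\le C\rho,\qquad|\nabla^kb|\le C_kb^{1-k},\qquad|\nabla^kRm|\le C_kb^{-2-k}, \tag{4.1}$$
$$\int_{\{\delta>\tau\}}b^{-4}\,dV\le C(\tau)\Lambda\qquad\text{for every }\tau>0. \tag{4.2}$$

*Proof.* **Step 1: local covers.** Let $r=u(x)$. Write $\tilde B(s)$ for the ball of radius $s\le r/4$ in $T_xM$, with the metric $\exp_x^*g$. After scaling to $r=1$, these metrics are uniformly bounded in every $C^k$, by (3.2).

If $\mu$ is a nonnegative measure on $M$, its local pull-back $\tilde\mu$ satisfies
$$\tilde\mu\big(\tilde B(r/20)\big)\le Cr^4\,\frac{\mu(B(x,r/20))}{\operatorname{Vol}B(x,r/20)}. \tag{4.3}$$
This is the counting argument of [CGT]. Suppose that some point of $B(x,r/20)$ has $n$ preimages in $\tilde B(r/20)$. Lifting paths through $x$ shows that every point of $B(x,r/20)$ has at least $n$ preimages in $\tilde B(3r/20)$. Hence $n\operatorname{Vol}B(x,r/20)\le Cr^4$, which gives (4.3).

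**Step 2: definition of $b$.** Fix a smooth radial function $\psi$ supported in the unit ball of $\mathbb R^4$, with $\int\psi=1$ and $\int|\xi|^2\psi=0$. Put
$$P_tf(y)=\int_{T_yM}f(\exp_yt\xi)\,\psi(\xi)\,d\xi.$$
On Euclidean space $P_t$ fixes quadratic polynomials. It also commutes with lifting to local covers. Computing on these covers, for $cu(x)\le t\le u(x)/1000$, gives
$$|\nabla^kP_tf|(x)\le C_kt^{-k}\sup_{B(x,2t)}|f|.$$

Let $t_m=a2^m$ for $m\in\mathbb Z$, where $a$ is a small absolute constant. Mollify the indicator function of $\{2^{m-1}\le u\le2^{m+2}\}$ at scale $t_m$ in the same way, but with a nonnegative kernel. Dividing by the sum over $m$ gives a partition of unity $\chi_m$, supported in $\{2^{m-2}<u<2^{m+3}\}$, with $|\nabla^k\chi_m|\le C_k2^{-mk}$. Define
$$b^2=\sum_m\chi_m\,P_{t_m}(u^2).$$
For small $a$ we have $u/2\le b\le2u$, and (4.1) follows.

**Step 3: points of large defect.** Consider the scale-invariant measure
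$$\mu=\mathcal D|_{M\setminus\bigcup B_j}+u^{-4}\,dV|_{\bigcup B_j}+|Rm|^2dV.$$
By (3.3) and (3.7), $\mu(M)\le C\Lambda$. We claim that there is $\gamma(\tau)>0$ such that
$$\delta(x)>\tau\quad\Longrightarrow\quad\mu\big(B(x,u(x)/20)\big)\ge\gamma(\tau)\,u(x)^{-4}\operatorname{Vol}B(x,u(x)/20). \tag{4.4}$$

Suppose not. Take a sequence of counterexamples, scaled so that $u(x)=1$, for which $\mu(B(x,1/20))/\operatorname{Vol}B(x,1/20)\to0$.

Eventually no $B_j$ meets $B(x,1/40)$. Otherwise $\ell_j\ge1/2$, so $B_j\cap B(x,1/20)$ contains a ball of radius $1/100$. By Bishop–Gromov, that ball carries a definite fraction of the volume of $B(x,1/20)$, which contradicts the definition of $\mu$.

Lift to $\tilde B(1/40)$. By (4.3), the mass of $\tilde\mu$ tends to zero. So the lifted metrics converge smoothly to a flat metric, which is Euclidean because we use normal coordinates.

A subsequence of the lifts of $w=u^2/2$ converges uniformly to a function $w_\infty$. As measures, $\nabla^2w-g=N\,dV-u\sigma$, and the total variation of the right side tends to zero. Thus $\nabla^2w_\infty$ is the Euclidean metric. By compactness in $BV$, we have $\nabla w\to\nabla w_\infty$ in $L^1_{\rm loc}$, so the identity $|\nabla w|^2=2w$ also passes to the limit.

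Since $w_\infty$ is quadratic, $b^2/2\to w_\infty$ uniformly near the origin. By (4.1) this convergence is smooth. Hence $\delta(x)\to0$, a contradiction. This proves (4.4).

**Step 4: covering.** Choose a maximal disjoint family of balls $B(x_\alpha,u(x_\alpha)/20)$ with $\delta(x_\alpha)>\tau$. Since $u$ is 1-Lipschitz, the balls $B(x_\alpha,u(x_\alpha)/8)$ cover $\{\delta>\tau\}$. Bishop–Gromov and (4.4) bound the left side of (4.2) by $C\mu(M)/\gamma(\tau)$. ∎

## 5. Proof of Theorem B and Corollary D

### 5.1. The smooth limit

Pass to a subsequence in which all the metrics belong to the same one of our three classes.

Balls of radius $1/(10m)$ centred in $K_i(m)$ have volume at least $cm^{-4}$. By (1.4), $K_i(m)$ is therefore covered by balls of radius $1/(5m)$, centred in $K_i(m)$, whose number is bounded independently of $i$. On the doubled balls, (F1) bounds the metric in every $C^k$ in normal coordinates. Moreover, by [CGT] and Bishop–Gromov,
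$$x\in K_i(m),\ \ r+\epsilon\le\rho_i(x)\quad\Longrightarrow\quad B(x,r)\subset K_i(m'),\qquad m'=m'(m,r,\epsilon). \tag{5.1}$$
Local Cheeger–Gromov compactness and a diagonal argument now give a subsequence whose thick parts converge to a critical manifold $X$. In the Kähler case we arrange that the complex structures converge too.

If $\rho_i(p_i)\to\infty$ along a subsequence, then $X$ is empty or complete and flat, and the theorem holds with $S=\emptyset$. So assume that $\rho_i(p_i)$ is bounded.

After passing to a further subsequence, $\rho_i\circ\phi_i\to\rho$ locally uniformly and $b_i\circ\phi_i\to b$ smoothly. The bounds (4.1) hold on $X$. By Fatou's lemma, so do (4.2) and
$$\operatorname{Vol}\{b\le s\}\le C\Lambda s^4. \tag{5.2}$$

By (5.1), $B(x,r)$ is relatively compact in $X$ whenever $r<\rho(x)$. Therefore $\hat g=b^{-2}g$ is complete. By (4.1), it has bounded curvature and $\delta$ is uniformly $\hat g$-Lipschitz. Write $\hat B$ for its balls and $\nu=b^{-4}dV$ for its volume measure.

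For all $\tau,L>0$, the $\hat g$-neighbourhood of radius $L$ of $\{\delta>\tau\}$ has finite $\nu$-measure. Indeed, take a maximal $c\tau$-separated subset of $\{\delta>\tau\}$. The balls of radius $c\tau/2$ about its points are disjoint and lie in $\{\delta>\tau/2\}$. Now apply Bishop–Gromov and (4.2).

### 5.2. Tubes

Fix a small absolute constant $\tau_0$. A *slice* is a compact component $\Sigma$ of a level set $\{b=t\}$ on which $\delta<2\tau_0$.

The second fundamental form of a slice is the restriction of $\nabla^2(b^2/2)/(b|\nabla b|)$. By the Gauss equation, the sectional curvatures of $(\Sigma,\hat g)$ lie in $[0.9,1.1]$. Hence its diameter is less than 4 and its fundamental group is finite. By Bishop's inequality and Klingenberg's injectivity radius estimate for simply connected, strictly quarter-pinched manifolds, the volume of its universal cover lies between $c$ and $C$.

Flow a slice along $\nabla b/|\nabla b|^2$ in both directions, for as long as it remains a slice. This sweeps out an open set $T\cong\Sigma\times(t_-,t_+)$ on which $b$ is the second coordinate. We call $T$ a *tube*. Two tubes that meet share a slice and hence coincide. With $n_T=|\pi_1\Sigma|$, the coarea formula gives
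$$\frac c{n_T}\log\frac{t'}t\le\nu\big(T\cap\{t<b<t'\}\big)\le\frac C{n_T}\log\frac{t'}t\qquad(t_-\le t<t'\le t_+). \tag{5.3}$$
In particular,
$$\operatorname{Vol}(T\cap\{b\le s\})\le C\min(s,t_+)^4/n_T. \tag{5.4}$$

Call $T$ *inner* if $t_-=0$ and *outer* if $t_+=\infty$. Apply (5.2) and (5.3) to finitely many tubes at a time, with $s$ small or large respectively. This gives
$$\sum_{T\text{ inner}}n_T^{-1}\le C\Lambda,\qquad\sum_{T\text{ outer}}n_T^{-1}\le C\Lambda. \tag{5.5}$$

Call $x$ *good* if $\delta\le\tau_0$ on $\hat B(x,10)$, and let $\mathcal B$ be the set of points that are not good. By §5.1, $\mathcal B$ and its 1-neighbourhood have finite $\nu$-measure.

Let $x$ be good. The curvature estimate above holds on the level set through $x$ inside $\hat B(x,10)$. Myers' argument shows that the component through $x$ is compact and lies in $\hat B(x,4)$, so it is a slice. A flow line along which $\log b$ changes by 2 has $\hat g$-length at most 3. Hence the tube through $x$ contains all levels in $[e^{-2}b(x),e^2b(x)]$, and this part of the tube contains $\hat B(x,1)$.

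It follows that the points of any tube with $b<et_-$ or $b>t_+/e$ belong to $\mathcal B$. By (5.3), a tube $T$ containing a good point $x$ therefore satisfies
$$\begin{aligned}\nu(T\cap\mathcal B\cap\{b\le b(x)\})&\ge c/n_T&&\text{if $T$ is not inner},\\ \nu(T\cap\mathcal B\cap\{b\ge b(x)\})&\ge c/n_T&&\text{if $T$ is not outer}.\end{aligned} \tag{5.6}$$

**Lemma 5.1.** *Let $X_0$ and $X_\infty$ be the unions of the inner and outer tubes, respectively.*

*(a) $\operatorname{Vol}(\{b\le s\}\setminus X_0)=o(s^4)$ as $s\to0$.*

*(b) $\operatorname{Vol}(\{b\le s\}\setminus X_\infty)=o(s^4)$ as $s\to\infty$.*

*(c) Fix $\kappa>0$. All $\kappa$-noncollapsed points with sufficiently small $\rho$ lie in finitely many inner tubes. All those with sufficiently large $\rho$ lie in finitely many outer tubes.*

*Proof.* Every point lies in $\mathcal B$ or is a good point of a tube. By (5.4) and (5.6), the volume in (a) is at most $Cs^4\nu(\mathcal B\cap\{b\le s\})$. This is $o(s^4)$ because $\nu(\mathcal B)<\infty$.

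Similarly, the volume in (b), divided by $s^4$, is at most
$$\int_{\mathcal B}\min(1,b/s)^4\,d\nu+C\sum_{T\text{ not outer}}\min(1,t_+(T)/s)^4\,\nu(T\cap\mathcal B).$$
This tends to zero by dominated convergence.

For (c), let $x$ be $\kappa$-noncollapsed. Then $\nu(\hat B(x,1))\ge c\kappa$, and $b$ is comparable to $b(x)$ on this ball. The 1-neighbourhood of $\mathcal B$ has finite measure, so $x$ is good once $b(x)$ is sufficiently small or large. By (5.3), its tube then has $n_T^{-1}\ge c\kappa$. By (5.6), this tube is inner when $b(x)$ is sufficiently small, and outer when $b(x)$ is sufficiently large. By (5.5), there are only finitely many such tubes. ∎

**Lemma 5.2.** *An inner tube has coordinates satisfying (2.1) as $b\to0$, with $|\Gamma|=n_T$ and $b/|z|\to1$. The same holds for an outer tube as $b\to\infty$.*

*Proof.* We treat an inner tube; the other case is identical. By (5.3), the diameter bound on slices and Bishop–Gromov, the $\hat g$-balls of any fixed radius far down the tube have volume bounded below. Since $\delta$ is Lipschitz and $\nu\{\delta>\tau\}<\infty$ for every $\tau$, we get $\delta\to0$ as $b\to0$ in $T$.

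Consequently, for any sequence $t_k\to0$, the spaces $(T,t_k^{-2}g,b/t_k)$, based on the level $t_k$, subconverge smoothly. The limit is flat. It carries a function $b$ onto $(0,\infty)$ with compact connected levels, $|\nabla b|=1$ and $\nabla^2(b^2/2)=g$. It is therefore a cone $(\mathbb R^4\setminus\{0\})/\Gamma$ with $|\Gamma|=n_T$.

We finish with the usual patching of annuli (cf. [TV1], [An]). For large $k$ there are embeddings
$$\Phi_k:\{2^{-k-3}<|z|<2^{-k+3}\}/\Gamma_k\to T$$
such that $\Phi_k^*g-g_0$ and $(b\circ\Phi_k)/|z|-1$ tend to zero in every scale-invariant $C^m$ norm.

There are only finitely many conjugacy classes of subgroups of $O(4)$ of order $n_T$. The rescaled transition maps $\Phi_{k+1}^{-1}\Phi_k$ subconverge to radius-preserving isometries of flat annuli, and such isometries extend to the cones. So we may take $\Gamma_k=\Gamma$ for large $k$. After composing the $\Phi_k$ successively with isometries of the cone, the transition maps tend to the identity. Interpolating between consecutive $\Phi_k$ with cutoff functions gives the required coordinates. ∎

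### 5.3. Conclusion

*Proof of Theorem B.* Add one point at the tip of each inner tube. Let $S$ be the set of added points, and put $O=X\cup S$. By Lemma 5.2 and (F2), $O$ is an orbifold. The tubes are disjoint, so $S$ is closed and discrete. In the Kähler case the parallel complex structure extends over the origin of each uniformizing chart.

Near $q\in S$ we have $\rho\le d(\cdot,q)$, because $\rho$ is 1-Lipschitz and tends to zero at $q$. Conversely, the curvature is bounded near $q$, and $B(x,r)$ is relatively compact in $X$ for $x$ near $q$ and $r<d(x,q)$. Smooth convergence gives $\rho(x)\ge r$. Together with (5.5), this proves (1).

For each inner tube it follows that $s^{-4}\operatorname{Vol}(T\cap\{\rho\le s\})\to\omega_4/n_T$. By (5.4) and (5.5), we may sum over the inner tubes using dominated convergence. Lemma 5.1(a) then gives (2).

Statement (3) follows from Lemmas 5.1(c) and 5.2. ∎

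*Proof of Corollary D.* A complete flat four-manifold is either $\mathbb R^4$ or has at most cubic volume growth, so we may assume that $M$ is not flat. Apply the preceding discussion to the constant sequence, so that $X=M$.

By Lemma 5.2, each outer tube defines an ALE end. Conversely, far out in an ALE end the points are uniformly noncollapsed and $\rho\to\infty$. By Lemma 5.1(c), each ALE end therefore comes from an outer tube.

For large $r$ we have $B(p,r)\subset\{b\le Cr\}$. By Lemma 5.1(b), only the outer tubes contribute to the limit of $r^{-4}\operatorname{Vol}B(p,r)$. Each contributes $\omega_4/n_T$, and (5.4) and (5.5) justify summing these limits. ∎

## 6. Proof of Theorem C

**Necessity.** In a multi-fold, sufficiently small balls centred in a given bounded set have volume at least $cr^4/n$, where $n$ is the largest order of a local group. Convergence of the volume measures gives $v\ge c/n>0$.

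**The limit space.** Now assume $v>0$. Passing to a subsequence does not decrease $v$. For all fixed $r$ and $R$, the $r$-balls centred in $B(p_i,R)$ have volume bounded below for large $i$. By (1.4) and Gromov's precompactness theorem, a subsequence converges to a proper geodesic space $(Y,p)$.

If $\rho_i(p_i)\to\infty$ along a subsequence, the convergence is smooth and $Y$ is flat, so all the assertions are immediate. Otherwise we may assume that $\rho_i\to\rho$ on $Y$ and that the conclusions of §5 hold. We may also assume that the measures $|Rm|^2dV$ converge weakly to a measure $\mathcal E$ of mass at most $\Lambda$.

Let $F=\{\rho=0\}$. By [CGT], every point of $Y\setminus F$ is a limit of points of $K_i(m)$ for some fixed $m$. Thus $Y\setminus F$ is identified with $X$, and the convergence is smooth there. By (1.3), $\operatorname{Vol}\{\rho_i\le s\}\le C_0\Lambda s^4$. Hence the volume measures converge to the Riemannian measure of $X$.

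Passing to the limit in (1.5) gives
$$\rho(y)<r\quad\Longrightarrow\quad\operatorname{Vol}B(y,r)\le Cr^4\,\mathcal E\big(\bar B(y,9r)\big). \tag{6.1}$$
By the definition of $v$, for every $R$ there are radii $r_k\to0$ such that
$$\operatorname{Vol}B(y,r_k)\ge cv\,r_k^4\quad\text{for all }y\in B(p,R). \tag{6.2}$$
These two statements show that $\mathcal E(\{q\})\ge cv$ for each $q\in F$. So $F$ has at most $C\Lambda/v$ points.

**Structure near $q\in F$.** Take $R>d(p,q)+1$, and let $d(y,q)=10r_k$. Then $\bar B(y,9r_k)$ lies in $B(q,20r_k)\setminus\{q\}$, whose $\mathcal E$-measure tends to zero. For large $k$, (6.1) and (6.2) give $r_k\le\rho(y)\le10r_k$. By Bishop–Gromov, $y$ is $cv$-noncollapsed.

By Lemma 5.1(c), these spheres about $q$ lie, for all large $k$, in a fixed finite family of inner tubes. The tip of each inner tube maps to a point of $F$. Since $b\to0$ on the spheres, we may discard the tubes whose tips do not map to $q$. Call the remaining tubes $T_1,\dots,T_n$, and truncate them at slices $\Sigma_j\subset\{b=t\}$ for a fixed small $t$.

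Let $y\ne q$ be close to $q$. A minimizing geodesic from $y$ to $q$ meets the small spheres, so it meets one of the truncated tubes. It meets none of the $\Sigma_j$, so $y$ lies in that tube. Hence a punctured neighbourhood of $q$ is exactly the union of the truncated tubes.

It follows that $S$ is finite and that $Y$ is obtained from $O$ by identifying points of $S$. Since $Y$ is connected and proper, $O$ has finitely many components and each is complete. So $Y$ is a multi-fold.

**The Kähler case.** We show that $n=1$. Choose $r$ so small that $\bar B(q,2r)\setminus\{q\}$ lies in the truncated tubes. Then choose $t'$ so small that each $T_j\cap\{b\le t'\}$ lies in $B(q,r/2)$. Let $q_i\to q$. For large $i$,
$$W_i=B(q_i,r)\cup\bigcup_{j=1}^n\phi_i\big(T_j\cap\{t'\le b\le t\}\big)$$
is a compact connected domain in $M_i$ with boundary $\bigsqcup_j\phi_i(\Sigma_j)$.

This boundary is strictly convex. Since the metric is Kähler, it is strictly pseudoconvex. By Kohn and Rossi [KR], a compact connected complex surface with strictly pseudoconvex boundary has connected boundary. Thus $n=1$, no points are identified, and $Y=O$. This proves (1).

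**The ends.** Suppose that $\operatorname{Vol}B(y,r_k)\ge v'r_k^4$ for all $y\in Y$, where $v'>0$ and $r_k\to\infty$. If $d(p,y)=10r_k$, then
$$\mathcal E(\bar B(y,9r_k))\le\mathcal E(Y\setminus B(p,r_k))\to0.$$
For large $k$, (6.1) gives $r_k\le\rho(y)\le11r_k$, so $y$ is $cv'$-noncollapsed.

By Lemma 5.1(c), these spheres about $p$ lie in finitely many outer tubes. Cut each of these tubes at a fixed slice. For large $k$ the sphere lies beyond these slices, and the slices lie in $B(p,10r_k)$. Following minimizing geodesics from $p$ shows that every point outside this ball lies in one of the cut tubes. These are ALE ends by Lemma 5.2. This proves (2). ∎

## 7. Examples

Both examples are complete, scalar-flat and locally conformally flat, with asymptotically Euclidean ends. For such a manifold with $e$ ends, the Chern–Gauss–Bonnet formula gives
$$\int|Rm|^2=32\pi^2\big(e-\chi(M)\big).$$

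**Example 1: the dependence in (1.4) is optimal.** On $\mathbb R^4\setminus\{x_1,\dots,x_k\}$, take the metric
$$\Big(1+\sum_j|x-x_j|^{-2}\Big)^2dx^2.$$
It has $k+1$ ends and $\chi=1-k$. So $\int|Rm|^2=64\pi^2k$, while $r^{-4}\operatorname{Vol}B(p,r)\to(k+1)\omega_4$.

**Example 2: collapsing bubbles.** On $S^3\times\mathbb R$, let
$$g_c=d\theta^2+\sin^2\theta\,g_{S^2}+dt^2,\qquad f=(\cosh t-\cos\theta)^{-1}.$$
Identify the cylinder with $\mathbb R^4\setminus\{0\}$, so that $|x|=e^t$ and the pole of $f$ is a unit vector $x_0$. Then $f^2g_c=4|x-x_0|^{-4}dx^2$, which is flat. For small $a>0$, put
$$f_a=a\sum_{k\in\mathbb Z}f(\theta,t+ka),\qquad g_a=f_a^2g_c.$$
This is a complete scalar-flat metric on $S^3\times(\mathbb R/a\mathbb Z)$ with one point removed. It has one end and $\chi=-1$, so $\int|Rm|^2=64\pi^2$ for every $a$.

Comparing the sum with an integral gives
$$\Big|f_a-\frac{2(\pi-\theta)}{\sin\theta}\Big|\le\frac a{1-\cos\theta}.$$
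Hence $f_a$ is comparable to $1/\theta$ for $\theta\ge2a$. This region is a capped neck of length comparable to $\log(1/a)$, and its cross-sections have bounded diameter. A unit ball centred at $\theta=\pi$ has volume $O(a)$.

For $\theta\le2a$ and $|t|\le a/2$, the terms with $k\ne0$ contribute $O(1/a)$ to $f_a$. Use the coordinate $z=2a(x-x_0)/|x-x_0|^2$. Uniformly in $a$, this region consists of a piece of bounded diameter and volume, together with an end $\{|z|\ge C\}$ on which $g_a=(1+O(|z|^{-2}))\,dz^2$.

Choose base points in the bounded piece. Let $a\to0$, and rescale so that the length of the neck tends to $L\in[0,\infty)$. The limit is $\mathbb R^4$ with a segment of length $L$ attached at the origin.

- If $L=0$, then $v=\omega_4$, so Theorem C applies. But (1.2) fails for every choice of constants, and the Sobolev constants are unbounded.
- If $L=1/2$, then all unit balls have volume at least $c$, but the limit is not a multi-fold. Theorem B still applies, with $O=\mathbb R^4$ and $S=\{0\}$.
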